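\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\gH}{\mathsf{H}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\gS}{\mathsf{S}}
\newcommand{\gO}{\mathsf{O}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
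\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\piorb}{\pi_1^{\mathrm{orb}}}

\begin{document}

\title[Bott's conjecture over all fields in cohomogeneity three]{Bott's conjecture over all fields for nonnegatively curved manifolds of cohomogeneity three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

According to a conjecture attributed to Bott, a closed simply connected manifold of nonnegative sectional curvature is \emph{elliptic}, i.e., the Betti numbers of its loop space grow at most polynomially for every field of coefficients (cf.\ \cite{Zi}). Most of the work on this problem concerns rational coefficients and manifolds with many isometries. Rational ellipticity is classical for homogeneous spaces. It is due to Grove and Halperin \cite{GH} in cohomogeneity one, and to Grove, Wilking and Yeager \cite{GWY,Ye} in cohomogeneity two, where almost nonnegative curvature suffices. In cohomogeneity three it was proved by Khalili Samani and Radeschi \cite{KR2} when the curvature is positive and the orbit space has no boundary, and by Gao and Liu \cite{GaL} for positively curved $6$-manifolds with an action of $\SO(3)$ or $\SU(2)$.

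We prove the conjecture in this range for all fields, in nonnegative curvature, and with no condition on the boundary.

\begin{main}\label{A}
Let $M$ be a closed simply connected manifold of nonnegative sectional curvature, on which a compact Lie group $\G$ acts isometrically with $\dim M/\G\le 3$. Then the Betti numbers of $\Omega M$ grow at most polynomially over every field.
\end{main}

The finite primes carry information about torsion and divisibility. For instance, we get

\begin{main}\label{B}
Let $M$ be as in Theorem \ref{A}. If $M$ is $(r-1)$-connected of dimension $2r+1\ge5$, then $H_r(M;\Z)$ is cyclic. If $M$ has dimension six, $H^3(M;\Z)=0$ and $b_2(M)\ge 2$, then the cubic form on $H^2(M;\Z)$ is not divisible by any prime.
\end{main}

Theorem \ref{A} is not a formal consequence of its rational counterpart. Consider the blow-up of the $\SO(3)$-invariant quadric in $\CP^4=P(\mathrm{Sym}^4\C^2)$ along the rational normal quartic. It has cohomogeneity three. The hyperplane class $h$ and the exceptional class $e$ satisfy
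\[
h^3=2,\qquad h^2e=0,\qquad he^2=-4,\qquad e^3=-10 .
\]
Its rational cohomology is a complete intersection, so it is rationally elliptic. But the cubic form is even, and the loop space homology grows exponentially over $\F_2$. The cause is an orbit with tetrahedral isotropy, which is invisible over $\mathbb{Q}$. Thus the main task is to control the orbits with finite isotropy, and this we do by proving

\begin{main}\label{C}
Let $M$ be as in Theorem \ref{A}, with $\G$ connected. Then one of the following holds.
\begin{enumerate}
\item[a)] $M/\G$ is standard, i.e., diffeomorphic in the sense of Section \ref{count} to a quotient of a nonnegatively curved symmetric space.
\item[b)] $M$ is the union of two invariant disc bundles, and the orbit space of their common boundary is a connected $2$-orbifold of positive Euler characteristic.
\item[c)] $M/\G$ is the $3$-sphere, and its singular set is a lollipop: an unknotted circle made of two edges of orders $2$ and $m$, with $m\ge3$ odd, and one more edge attached at one of the two vertices. The other vertex and the free end are the only non-orbifold points.
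\end{enumerate}
\end{main}

Our proof of Theorem \ref{C} combines the orbifold theorem with two tools from the study of circle actions on $4$-manifolds. One is the angle count of Hsiang and Kleiner \cite{HK} (see also \cite{Kl,SY}). The other is the observation of Grove and Wilking \cite{GW} that a cover branched along singular strata keeps the lower curvature bound while it multiplies the singular points. We also adapt their discussion of equality in the angle count. Branched covers were used in \cite{KR2} to list the possible singular graphs in positive curvature without boundary, and the graphs of Section \ref{graph} appear in \cite{GaL} for $\SO(3)$ actions on positively curved $6$-manifolds. Here we must in addition deal with the equality case and with the boundary.

In cases a) and b) ellipticity follows by counting geodesics, a method used for group actions in \cite{GWY,KR1}. In case c) we have neither a model nor a decomposition into disc bundles, but at each prime there is a homological substitute for the latter.

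\section{The orbit space}\label{orbit}

We may assume that $\G$ is connected, and we write $X=M/\G$. It suffices to prove Theorem \ref{A} for the fields $\F_p$. We call a connected space \emph{elliptic} if its fundamental group is finite and its loop space satisfies the conclusion of that theorem.

In proving Theorem \ref{A} we may also assume that $\G$ is semisimple. Indeed, a finite cover of $\G$ is $\T^r\times\G'$ with $\G'$ semisimple. The manifold $M'=(\gS^3)^r\times_{\T^r}M$ is simply connected and nonnegatively curved, its quotient by $(\gS^3)^r\times \G'$ is $X$, and $\Omega M'\simeq\T^r\times\Omega(\gS^3)^r\times\Omega M$. For $\G$ semisimple and simply connected every orbit is elliptic, by the fibration $\Omega\G\to\Omega(\G/\gH)\to\gH$.

\smallskip

By \cite{LT}, $X$ is a Riemannian orbifold precisely at the points whose slice representation is polar. We call the other points \emph{thin}, and denote their complement by $X_0$. Representations of cohomogeneity at most two are polar, so thin points are isolated and occur only if $\dim X=3$. We will need the following known fact (cf.\ \cite[\S2.4]{GL}).

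\begin{lem}[Reflections]\label{refl}
The orbits of maximal dimension form the set $X_0-\partial X$, and $\W=\piorb(X_0)$ is generated by reflections.
\end{lem}

\begin{proof}
Let $M_{\rm reg}$ be the union of these orbits. The remaining strata have codimension at least two, and a circle linking a stratum of codimension two can be chosen inside an orbit. Such circles normally generate $\pi_1(M_{\rm reg})$, so $\piorb(M_{\rm reg}/\G)=1$. In particular $M_{\rm reg}/\G$ has no boundary. Since a smaller orbit with polar slice representation lies in $\partial X$, both claims follow.
\end{proof}

For real numbers $a,b\ge1$ let $\Sph_{a,b}$ be the surface of revolution
\begin{equation}\label{spindle}
dt^2+f(t)^2d\theta^2,\qquad f(t)=\frac{\sin t\cos t}{\sqrt{a^2\cos^2t+b^2\sin^2t}}\le\frac1{a+b},\qquad 0\le t\le\frac\pi2 .
\end{equation}
Its poles have cone angles $2\pi/a$ and $2\pi/b$, and $\Sph_{1,1}=\Sph^2(1/2)$. For integers $a,b$ it is the quotient of $\Sph^3$ by $\{(u,w)\in\T^2: u^aw^b=1\}$. Straume's classification \cite{St} (see \cite[\S\S2.4, 3.3]{GL}) gives

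\begin{lem}[Thin Points]\label{thin}
The space of directions at a thin point $x$ is the quotient of some $\Sph_{a,b}$, with $a,b$ coprime integers, by a finite group of isometries. If $x\notin\partial X$, the identity component of the isotropy group acts on the slice as a circle. If $x\in\partial X$, then $ab\le2$.
\end{lem}

For the last claim, note that $ab>2$ occurs in the classification only when the identity component acts as a circle. All nearby orbits then have maximal dimension, so $x\notin\partial X$ by Lemma \ref{refl}.

The next two lemmas carry submanifolds and metrics from $X$ to $M$.

\begin{lem}\label{linear}
Let $\sigma$ be a direction at $x\in X$, and let $\sigma^\perp$ be the set of directions at distance $\pi/2$ from it. Suppose that no direction is farther from $\sigma$, and that $\sigma$ is the only direction at distance $\pi/2$ from all of $\sigma^\perp$. Then the cones over $\sigma$ and $\sigma^\perp$ lift to complementary linear subspaces of the slice.
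\end{lem}

\begin{proof}
Let $U$ be the orbit of unit vectors over $\sigma$. Its center of mass vanishes, since otherwise the opposite vector would make an obtuse angle with all of $U$. Hence $\langle w,U\rangle\le0$ implies $w\perp U$, and $U^\perp$ is the preimage of the cone over $\sigma^\perp$. By the last assumption every unit vector in the span of $U$ lies over $\sigma$.
\end{proof}

\begin{lem}[Lifting]\label{lift}
A Riemannian orbifold metric on $X_0$, which near each thin point is induced by a smooth invariant metric, is induced by an invariant metric on $M$.
\end{lem}

\begin{proof}
By Mendes \cite{Me}, a metric on a section of a polar action which is invariant under the generalized Weyl group extends to an invariant metric with the same section. Applied to the slices this gives lifts near all points of $X_0$. The quotient metric is determined by the dual metric on the covectors annihilating the orbits. So we can patch the dual metrics with an invariant partition of unity.
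\end{proof}

\section{Counting geodesics}\label{count}

In this section there is no curvature assumption, and $M$ is any closed manifold with finite fundamental group. By Gromov \cite{Gr}, for each metric there is a constant $C$ such that the homology in degree $j$ of the space $\Omega_{x,y}M\simeq\Omega M$ of paths from $x$ to $y$ is carried by paths of length at most $C(j+1)$.

\begin{lem}\label{morse}
Let $L\subset M$ be a closed elliptic submanifold, let $x\in L$, and suppose that $y$ is not a focal point of $L$. Let $\nu$ be the number of geodesics of length at most $\ell$ which start normally to $L$ and end at $y$. Then the classes in $H_j(\Omega_{x,y}M)$ carried by paths shorter than $\ell$ span a space of dimension at most $\nu\sum_{i\le j}b_i(\Omega L)$.
\end{lem}

\begin{proof}
The inclusion of $\Omega_{x,y}M$ into the space of paths from $L$ to $y$ has homotopy fiber $\Omega L$. By Morse theory the paths shorter than $\ell$ in the latter space form, up to homotopy, a complex with at most $\nu$ cells. The classes in question come from the part of the fibration over this complex.
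\end{proof}

\begin{lem}[Disc Bundles]\label{disc}
If $M$ is the union of two disc bundles whose common boundary $E$ is elliptic, then $M$ is elliptic.
\end{lem}

\begin{proof}
Use connection metrics near the zero sections and a metric $dt^2+g_t$ on the region $E\times I$ between them. A geodesic normal to $E$ remains normal to all the concentric sphere bundles. It arrives at a given point of $E\times I$ with velocity $\pm\partial_t$, so $\nu$ grows linearly in $\ell$.
\end{proof}

A \emph{model} is a compact quotient $N/\K$ of dimension at most three, where $N$ is a simply connected symmetric space of nonnegative curvature and $\K$ is a closed group of isometries. If there are thin points we require $N$ to be compact. We call $X$ \emph{standard} if some homeomorphism to a model restricts to an orbifold diffeomorphism between the complements of the thin points.

\begin{thm}[Models]\label{model}
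If $\G$ is connected and semisimple and $X=M/\G$ is standard, then $M$ is elliptic.
\end{thm}

\begin{proof}
We will apply Lemma \ref{morse} to a principal orbit $L$. Projections of horizontal geodesics are called quotient geodesics. They depend only on the metric of the quotient (\cite{LT}, \cite[\S2.5]{GL}). If $y$ is principal, $\nu$ is the number of quotient geodesics of length at most $\ell$ between the images $\bar x$ and $\bar y$.

Let $h$ be the metric of $N$. Its exponential map does not increase lengths. So by the area formula the number $\nu$, taken in $N/\K$, has integral at most $C\ell^3$ with respect to $\bar y$, for $\ell\ge1$. The geodesics issuing from thin points sweep out a null set in the unit tangent bundle of the principal stratum. Hence for each $\ell$ we can choose principal points $\bar x,\bar y$ such that $\nu\le C'\ell^3$, and such that these $\nu$ geodesics are nondegenerate and miss the thin points. If there are no thin points, we lift the metric of $N/\K$ to $M$ and are done by Gromov's estimate.

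In general we first change the model near the thin points. The orbifolds of Lemma \ref{thin} are determined up to isometry by their diffeomorphism types, and a diffeomorphism between two of them is isotopic to an isometry. So we may assume that near each thin point the identification $X=N/\K$ is, in exponential coordinates, an isometry of tangent cones. On a tube about the corresponding orbit in $N$ let $h_0$ be the connection metric of the canonical connection of the homogeneous normal bundle. It agrees with $h$ along the orbit, and its quotient is the tangent cone. Interpolating between the radii $\eps$ and $2\eps$, we get invariant metrics $h_\eps$ which equal $h_0$ on the $\eps$-tubes, equal $h$ outside the $2\eps$-tubes, converge to $h$ in $C^0$, and are bounded in $C^1$.

As $\eps\to0$, horizontal $h_\eps$-geodesics subconverge in $C^1$. A limit is an $h$-geodesic off the thin orbits and is normal to them where it meets them, so it is an $h$-geodesic. Consequently the bound $\nu\le C'\ell^3$ persists for $h_\eps$ and for all endpoints near $\bar y$, once $\eps$ is small.

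By Lemma \ref{lift} the quotient metric of $h_\eps$ is induced by a metric $g_\eps$ on $M$. These quotient metrics are uniformly bi-Lipschitz to that of a fixed invariant metric. By Gromov's estimate for the fixed metric, $H_j(\Omega_{x,y}M)$ is carried by a compact family of piecewise smooth paths whose projections have $g_\eps$-length less than $\ell=C''(j+1)$, where $C''$ is independent of $j,x,y$ and $\eps$. For this $\ell$ choose $\bar x,\bar y$ and $\eps$ as above, and move $y$ slightly so that it is not focal. A Cheeger deformation of $g_\eps$ does not change the horizontal geodesics, and it makes the length of each path decrease to the length of its projection. By compactness it eventually makes the whole family shorter than $\ell$. Lemma \ref{morse} now bounds $b_j(\Omega M)$ by a polynomial in $j$.
\end{proof}

\section{A spherical branched cover}\label{cover}

We return to the assumptions of Theorem \ref{C}. In Sections \ref{cover} to \ref{graph} we suppose that $X$ has a thin point.

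From $3$-dimensional topology we will use the following. A closed orientable $3$-orbifold with finite fundamental group and no bad $2$-suborbifold is spherical, and in particular irreducible \cite{BLP,KL}. Smooth actions of finite groups on $\Sph^3$ and $\Disc^3$ are conjugate to linear ones \cite{DL}. An action on $\Sph^2\times I$ which preserves a union of at most two vertical arcs is conjugate, together with these arcs, to a product action \cite{DL,MS}. Finally, homeomorphic $3$-orbifolds are diffeomorphic.

\smallskip

Let $Y$ be the completion of the universal orbifold cover $Y_0$ of $X_0$, so that $X=Y/\W$. In any cover, the points over thin points will again be called thin. Since $Y_0$ is orientable, the space of directions at a thin point of $Y$ is some $\Sph_{a,b}$ with integers $a,b$, or a quotient of $\Sph^2(1/2)$ with three cone points. Hence $Y$ is a simply connected $3$-manifold without boundary.

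The singular set of $Y$ is a graph $\Gamma$. An edge of \emph{order} $m\ge2$ has cone angle $2\pi/m$. The vertices are the thin points, which have valence at most three, and orbifold points of valence three. At any vertex of valence three the orders are $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.

An orbifold with underlying space $Y$ is \emph{subordinate} if its singular edges belong to $\Gamma$ and their orders do not exceed those in $\Gamma$. The next lemma extends \cite[Lemma 2.3]{GW}.

\begin{lem}[At Most Four]\label{four}
Let $Z$ be $Y$ or the universal cover of a subordinate orbifold, with the lifted length metric. Then $Z$ is an Alexandrov space of nonnegative curvature with at most four thin points. In particular $Y$ is the $3$-sphere, and $\W$ and the fundamental groups of all subordinate orbifolds are finite.
\end{lem}

\begin{proof}
All cone angles in $Z$ are at most $2\pi$. At a thin point the space of directions is some $\Sph_{a,b}$ with real $a,b\ge1$, or a cone sphere of curvature $4$. In both cases it admits a map to $\Sph^2(1/2)$ which does not decrease distances. At the other points it is a cone sphere of curvature $1$. Call a point \emph{regular} if this sphere has no cone points, and \emph{singular} otherwise; thin points count as singular. The regular points form a dense Riemannian manifold of nonnegative curvature.

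If a shortest path passes through a singular point, the space of directions there is a suspension whose two cone points are the directions of the path. The path then runs along singular edges near that point, and hence everywhere. So the regular set is convex, and its completion $Z$ has nonnegative curvature by Petrunin's globalization theorem \cite{Pe}.

By \cite[Lemma 2.6]{GW}, a nonnegatively curved Alexandrov $3$-space has at most four points whose spaces of directions are dominated by $\Sph^2(1/2)$. The deck groups permute the thin points with finite stabilizers, so they are finite.
\end{proof}

We now choose a particular subordinate orbifold. Let $\Gamma_0$ be obtained from $\Gamma$ by repeatedly deleting edges with a free end, and isolated points. A \emph{chain} is a component of the complement in $\Gamma_0$ of its points of valence three. Give each chain the least order of the edges in it. This defines a $\W$-invariant subordinate orbifold $\cO$. An edge of $\Gamma_0$ is \emph{heavy} if its order exceeds that of its chain.

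\begin{lem}[Sphericity]\label{sph}
$\cO=\Sph^3/\Lambda$ for a finite group $\Lambda\subset\SO(4)$.
\end{lem}

\begin{proof}
By Lemma \ref{four} we only have to exclude a sphere $S$ which meets $\Gamma_0$ transversally in one point, or in two points of different orders in $\cO$.

Let $\Gamma_1$ be the union of the cycles of $\Gamma$, with order $2$ on every edge. This subordinate orbifold has no bad suborbifold, because a cycle crosses a sphere an even number of times. It is therefore spherical. Now $S$ meets $\Gamma_1$ in no point or in two points, so it bounds a ball $B$ which meets $\Gamma_1$ in at most an arc. Then $B\cap\Gamma_0$ is a forest whose ends all lie on $S$. As there are at most two ends, it is an arc inside a single chain, a contradiction.
\end{proof}

From now on $Z\cong\Sph^3$ denotes the universal cover of $\cO$ with the metric of Lemma \ref{four}. The lifts of $\W$ form a finite group $\hat\Lambda$ of isometries with $Z/\hat\Lambda=X$. The singular edges of $Z$ are the lifts of the deleted edges and of the heavy edges. The number of thin points in $Z$ is
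\begin{equation}\label{n}
n=\sum_{P\in Y\ \mathrm{thin}}[\Lambda:\Lambda_P]\le4,
\end{equation}
where $\Lambda_P$ is the local group of $\cO$ at $P$. That $Y_0$ is simply connected enters through

\begin{lem}\label{sc}
\begin{enumerate}
\item[a)] No prime divides the orders of all edges of a cycle in $\Gamma$.
\item[b)] $\Lambda$ is generated by the pointwise stabilizers of the lifts of the heavy edges.
\end{enumerate}
\end{lem}

\begin{proof}
In a), the linking number with the cycle modulo that prime would be a nontrivial homomorphism on $\piorb(Y_0)$. In b), the stabilizers generate a normal subgroup $\Lambda'$. The meridian $\mu$ of an edge of order $m$ in $\Gamma$ satisfies $\mu^m=1$ in $\Lambda/\Lambda'$. So $\Lambda/\Lambda'$ is a quotient of $\piorb(Y_0)$.
\end{proof}

\section{Rigidity for four thin points}\label{rigid}

The \emph{perimeter} of three directions is the sum of their mutual distances. At a thin point it is at most $\pi$, since this is true in $\Sph^2(1/2)$. The following is modelled on \cite[Section 4]{GW}.

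\begin{lem}[Equality]\label{equal}
Let $z_1,\dots,z_4\in Z$ be distinct points at which all perimeters are at most $\pi$, and join them by any six shortest paths.
\begin{enumerate}
\item[a)] The three directions at each $z_i$ have perimeter $\pi$. All angles equal their comparison angles, and the four comparison triangles are congruent.
\item[b)] If $z_i$ is thin, its space of directions is some $\Sph_{a,b}$, and every cone point is one of the three directions. Regarded as points of $\Sph_{1,1}$, the directions have the same distances and lie on a great circle, which passes through the poles unless $a=b=1$.
\end{enumerate}
\end{lem}

\begin{proof}
a) The twelve angles add up to at least $4\pi$ when grouped by triangles, and to at most $4\pi$ when grouped by vertices. So equality holds throughout. Unfold three of the comparison triangles around the fourth. Since the angle sums at the vertices are $\pi$, we get one large triangle divided by its midlines.

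b) Suppose first that the space of directions has curvature at least $4$. If no two of the directions are at distance $\pi/2$, their comparison triangle is a great circle of $\Sph^2(1/2)$, and then each of them is at distance $\pi/2$ from a point of the opposite side. In either case the diameter is $\pi/2$, so the space is a suspension $\Sph_{a,a}$.

It remains to consider $\Sph_{a,b}\ne\Sph_{1,1}$. By \eqref{spindle} the identity map $\Sph_{1,1}\to\Sph_{a,b}$ strictly shortens every path that does not run along meridians. As the perimeter is $\pi$, the three distances are the same in both spaces, and every shortest arc of $\Sph_{1,1}$ between two of the points runs along meridians. If two of them are antipodal, they are therefore the poles. Otherwise the three arcs form a great circle through the poles, and a cone point cannot lie in the interior of a shortest path.
\end{proof}

\begin{thm}\label{nfour}
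If $n=4$, one of the following holds.
\begin{enumerate}
\item[a)] $Y$ has four thin points, and $\Gamma$ lies in a $\W$-invariant unknotted circle.
\item[b)] The singular set of $Z$ lies in a $\hat\Lambda$-invariant union of two disjoint shortest paths, whose endpoints are the thin points.
\item[c)] $\Gamma$ consists of four points. The image of $\W$ in their permutation group has order divisible by three, and the kernel is trivial or generated by one reflection.
\end{enumerate}
\end{thm}

\begin{proof}
Join the thin points $z_1,\dots,z_4$ by shortest paths. We claim that every singular edge of $Z$ lies on one of them. For an edge starting at a thin point this is Lemma \ref{equal} b). No further singular edge meets such a path at an interior point, where the space of directions is a suspension. So it suffices to see that every component of the singular set contains a thin point. A deleted edge is connected by deleted edges to a free end of $\Gamma$, which is thin. A heavy edge has an endpoint in the interior of its chain, and this point is thin or lies on a deleted edge. The claim follows.

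\smallskip

\emph{Case 1. Some angle is $\pi/2$.} By Lemma \ref{equal} a) the distances are those of a planar rectangle $z_1z_2z_3z_4$. In $\Sph_{a,b}$ a point has at most one point at distance $\pi/2$, and such a pair consists of the poles unless $a=b=1$. Hence the four sides are unique, and their union $c$ is $\hat\Lambda$-invariant and contains all singular edges.

By the equality case of Toponogov's theorem \cite{GM}, the two hinges at $z_1$ formed by a side and the chosen diagonal span flat triangles $z_1z_2z_3$ and $z_1z_4z_3$. Suppose $z$ lies in both, with positions $z'$ and $z''$ in the planar rectangle. Its distances to $z_1$ and $z_3$ show that $z''$ is the mirror image of $z'$ in the diagonal. Comparison on the first triangle gives $|z_4-z''|=d(z_4,z)\ge|z_4-z'|$, so $z$ lies on the diagonal. Thus $c$ bounds an embedded disc and is an unknotted circle.

An isometry of $c$ which fixes an arc is the identity. By Lemma \ref{sc} b), $\Lambda$ therefore fixes $c$ pointwise. So $\Lambda$ is trivial or a group of rotations with axis $c$, and the image of $c$ in $Y$ is the circle required in a).

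\smallskip

\emph{Case 2. All angles are acute.} Any two of the directions at $z_i$ determine the third, so the six paths are unique. At most one of these directions is a cone point. Hence the singular edges lie on at most two of the paths, and two such paths have no common endpoint. The distances are those of a nondegenerate Euclidean tetrahedron. By comparison, a point $z$ on the path $z_1z_2$ then satisfies $d(z_3,z)+d(z,z_4)>d(z_3,z_4)$, so opposite paths are disjoint.

Thus b) holds if there is a singular edge. If there is none, $\Lambda=1$ by Lemma \ref{sc} b), and $\Gamma$ consists of four points. If $\W$ permutes them through a $2$-group, it preserves a splitting into pairs, and b) holds again. Otherwise we are in case c), since an isometry fixing all four points fixes a great circle of directions at $z_1$.
\end{proof}

\section{At most three thin points}\label{graph}

\begin{thm}\label{nthree}
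If $n\le3$, then $\Gamma$ is one of the following.
\begin{enumerate}
\item[a)] A subset of an unknotted circle.
\item[b)] A tripod with orders $(2,2,m)$, whose thin points are its three free ends.
\item[c)] A lollipop as in Theorem \ref{C}.
\item[d)] The singular graph of $\Sph^3/\D_3$, where $\D_3\subset\SO(3)$ is dihedral of order six, with one edge of order $2$ divided into edges of orders $2$ and $3$ by the only thin point.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Case 1. $\Lambda=1$.} Then $\Gamma$ is a forest, and all its vertices of valence at most two are thin. So either a) holds, or $\Gamma$ is a tripod whose center $v$ is not thin. We have to exclude the orders $(2,3,m)$ with $m=3,4,5$.

The space of directions at $v$ is the double of a spherical triangle $\Delta$. Of three points in the double, two lie in the same sheet. Extend the segment between them to a chord, and join the ends of the chord to the third point. This shows that their perimeter is at most that of a triangle inside $\Delta$, and hence at most that of $\Delta$. The latter is $\pi$, $3\pi/4$ or $\pi/2$ for $m=3,4,5$. Lemma \ref{equal} applied to $v$ and the three ends excludes $m=4,5$.

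Let $m=3$. By part b) of the same lemma the shortest paths to $v$ are the edges. The angles at $v$, and hence at each of the four points, are $\alpha,\alpha,\beta$, where $\cos\alpha=1/\sqrt3$ and $\cos\beta=1/3$. Consider an end with space of directions $\Sph_{3,1}$. The directions to the other two ends lie on opposite meridians, at distances $t_1=\alpha$ and $t_2\in\{\alpha,\beta\}$ from the cone point, and their distance must be $\pi-t_1-t_2$. The cosine of this distance is
\[
\max_\theta\,(\sin t_1\sin t_2\cos\theta-\cos t_1\cos t_2\cos3\theta),
\]
so the maximum would be attained at $\theta=0$. But there the second derivative is positive, since $9\cot t_1\cot t_2\ge9/4$.

\smallskip

\emph{Case 2. $\Lambda\ne1$, and some thin point is not in $\Gamma_0$.} By \eqref{n} we have $|\Lambda|\le3$, so $\Gamma_0$ is an unknotted circle of order $|\Lambda|$ in $\cO$. By Lemma \ref{sc} a) it contains at least two vertices of $\Gamma$. Each of them is thin, contributing $1$ to $n$, or has a tree attached whose free end contributes $|\Lambda|$. The only possibility is that $|\Lambda|=2$, that one vertex is thin, and that a single edge is attached at the other. By Lemma \ref{sc} a) the heavy edge has odd order. This is c).

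\smallskip

\emph{Case 3. $\Lambda\ne1$, and all thin points are in $\Gamma_0$.} Then $\Gamma=\Gamma_0$. There is a heavy edge by Lemma \ref{sc} b), so its chain contains a thin point $P$. Here $\Lambda_P=\Z_r$, where $r$ is the order of the chain, and $[\Lambda:\Z_r]\le3$.

If the chain is a circle it contains two thin points. Then $\Lambda=\Z_r$, and a) holds. Otherwise the chain ends at a point whose local group is not cyclic and contains $\Z_r$. This group is all of $\Lambda$. So $\Lambda\subset\SO(3)$, and $\Gamma$ consists of three chains with common endpoints.

If the index is two, $\Lambda$ is dihedral of order $2r$. A point of the other two chains has $r\ge2$ preimages, so it is not thin. These chains then form a cycle of two edges of order $2$, contrary to Lemma \ref{sc} a).

So the index is three, $\Lambda=\D_3$, $r=2$, and $P$ is the only thin point. The edges at $P$ have orders $2$ and $l$, with $l$ odd by Lemma \ref{sc} a). The preimages $z_1,z_2,z_3$ of $P$ are equidistant, with spaces of directions $\Sph_{1,l/2}$. The involution fixing $z_1$ rotates this space by $\pi$, and takes a shortest path to $z_2$ to a shortest path to $z_3$. The angle between the two paths is at least $\pi/3$ by comparison, and at most $\pi/(1+l/2)$ by \eqref{spindle}. Hence $l=3$, which is d).
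\end{proof}

\section{Models and disc bundles}\label{proofC}

In this section we prove Theorem \ref{C}. What remains is to take the action of $\W$ into account.

\medskip
\noindent{\bf No thin points.} The universal cover of the orbifold $X$ splits as $\R^j\times Q$ with $Q$ compact \cite{BZ}. If $Q$ is a point, $X$ is flat. If $\dim Q=3$, then $Q=\Sph^3$ by the classification of compact nonnegatively curved $3$-orbifolds \cite[Section 5]{KL}, and the deck group is linear. If $\dim Q=2$, there is a diffeomorphism $Q\to\Sph_{a,b}=\Sph^3/\gS^1$ which takes the compact group of isometries of $Q$ to isometries, and the deck group lifts to a closed group of isometries of $\R^j\times\Sph^3$. In all cases $X$ is standard. The last argument also shows that every closed $2$-orbifold of positive Euler characteristic is standard.

\medskip
\noindent{\bf Disc bundles.} In three situations we choose disjoint sets $A$ and $B$, each a point or an arc, whose union is invariant and contains the thin points.

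\begin{enumerate}
\item[(i)] Theorem \ref{nthree} a) with at most two thin points. If there are two, these are $A$ and $B$. If there is only one, $A$, then $\Gamma=A$ by Lemma \ref{sc} a), and we let $B$ be another fixed point of the linear group $\W$.
\item[(ii)] Theorem \ref{nthree} b) with $m\ge3$. Let $A$ be the edge of order $m$. The complement of an invariant regular neighborhood of $\Gamma$ is a ball with a linear action. Leave the other two free ends along the geodesics through the smooth poles, and join these by a chord of the ball. Rounding the corners gives an invariant arc $B$, which forms an unknotted circle with the edges of order $2$. We take it to be geodesic near its midpoint.
\item[(iii)] Theorem \ref{nfour} b). Here $A$ and $B$ are the two paths, and we work in $Z$ with the group $\hat\Lambda$.
\end{enumerate}

The image in $X$ of any of these arcs runs inside one stratum, except at its ends. An end is a thin point which the arc leaves through a pole (any direction is a pole of $\Sph_{1,1}$), the center of the tripod, or a midpoint at which the arc is reversed. Lemma \ref{linear} applies at each of them. So the preimage of $A\cup B$ in $M$ is a smooth submanifold.

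The complement of small tubes about $A$ and $B$ is $\Sph^2\times I$ with at most two vertical singular arcs, and it covers its image in $X$ as an orbifold. The group acts on it as a product. If $A$ and $B$ are not interchanged, the coordinate of $I$ lifts to a function without critical points on the corresponding part of $M$, and b) of Theorem \ref{C} holds. If they are, use Lemma \ref{lift} to make the metric a product near the middle sphere. By Lemma \ref{linear} the preimage of that sphere is smooth, and it serves as the base of the second disc bundle.

\medskip
\noindent{\bf Circles.} Consider Theorem \ref{nthree} a) with three thin points. We claim that the unknotted circle $c\supset\Gamma$ can be chosen $\W$-invariant. If $\Gamma$ is a circle there is nothing to prove. If it has no edges, linearize $\W$ and take the round circle through the three points. Otherwise $\Gamma$ is an arc, possibly together with a point. As in (ii) we close the arc by a chord of the complementary ball, or by two segments through the remaining point.

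In this case and in Theorem \ref{nfour} a), $c$ is divided into $r=3$ or $4$ arcs. Let $m_1,\dots,m_r$ be their orders, with $m_j=1$ for an arc not in $\Gamma$. By linearizing on the double cover branched along $c$, we may assume that $c$ is a great circle and $\W\subset\gO(2)\times\gO(2)$.

Let $\T^r$ act in the usual way on $N=\Sph^5$ or $\Sph^3\times\Sph^3$. Number the complex coordinates so that their zero sets give the sides of the polygon $N/\T^r$ in cyclic order, and put
\[
\K=\{u\in\T^r: u_1^{m_1}\cdots u_r^{m_r}=1\}.
\]
Then $N/\K$ is the join of the boundary of the polygon with the circle $\T^r/\K$. The sides have orders $m_j$, and the vertices are thin. The torus, complex conjugation and the symmetries of the labelled polygon act isometrically on $N$ and normalize $\K$. They induce on $N/\K$ the product of $\gO(2)$ with the symmetry group of the labelled polygon, and this contains a conjugate of $\W$. So $X$ is standard.

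\medskip
\noindent{\bf The tripod $(2,2,2)$.} Regard $N=\SU(3)/\SO(3)$ as the set of symmetric matrices in $\SU(3)$, with the diagonal torus acting by $S\mapsto uSu$. The points with nontrivial isotropy are the matrices with a diagonal entry of modulus one. Their orbits form three arcs of order $2$, each running from the orbit of diagonal matrices to an orbit with circle isotropy. So $N/\T^2$ is the $3$-sphere with a tripod $(2,2,2)$. Signed permutation matrices and complex conjugation induce all twelve isometries of the space of directions at its center. Now $\W$ acts faithfully on the space of directions at the center of $\Gamma$. This determines its action on a regular neighborhood of $\Gamma$, and then on the complementary ball. So $X$ is standard.

\medskip
\noindent{\bf Four isolated points.} In Theorem \ref{nfour} c), $\W$ is a linear reflection group by Lemma \ref{refl}. Its image in the permutation group is generated by involutions, so it is the symmetric group on three or four letters. Thus $\W$ has type $A_2$, $A_3$, $A_2\times A_1$ or $A_3\times A_1$, and the thin points lie on the mirror of the factor $A_1$ if there is one. For $A_3$ they form one orbit with stabilizer $A_2$. For $A_2$ they consist of a fixed point and an orbit of length three. In each of the four cases this determines the chamber $X$ and its thin points up to diffeomorphism.

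All four occur for $N=(\Sph^2)^3$ with the diagonal action of $\SO(3)$. This action is free except at the four orbits of collinear triples. The quotient is the double of the convex body of Gram matrices of three unit vectors. Permutations of the factors and their antipodal maps induce on it the tetrahedral group $A_3$ and the reflection of the double, and we take the appropriate subgroup.

\medskip
\noindent{\bf The remaining graphs.} In Theorem \ref{nthree} c) and d), $\W$ fixes a thin point with space of directions $\Sph_{2,m}$, where $m\ge3$ is odd. By Lemma \ref{thin} this point lies on no mirror, so $\W=1$ by Lemma \ref{refl}. Case c) now gives c) of Theorem \ref{C}.

In case d) the pair $(X,\Gamma)$ is unique up to diffeomorphism. A model is $\Sph^6/\SO(3)$ for the irreducible action on harmonic cubics. Indeed, this action has a single orbit of smaller dimension, with circle isotropy and slice weights $(2,3)$. Positive curvature excludes $n=4$ by Lemma \ref{equal} a), and among the graphs of Theorem \ref{nthree} only d) has a single thin point of valence two. This proves Theorem \ref{C}. \qed

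\section{Lollipops and the proof of Theorems A and B}\label{lolli}

Let $\G$ be semisimple. In case a) of Theorem \ref{C}, $M$ is elliptic by Theorem \ref{model}. In case b), let $E$ be the common boundary. Its orbits of maximal dimension fiber over the interior of $E/\G$, which has finite orbifold fundamental group, and the other orbits have codimension at least two. Hence $\pi_1(E)$ is finite. Since $E/\G$ is standard, Theorem \ref{model} applies to $E$, and Lemma \ref{disc} then applies to $M$. So Theorem \ref{A} follows from

\begin{thm}[Lollipop]
In case c) of Theorem \ref{C}, $M$ is elliptic.
\end{thm}

\begin{proof}
Fix a prime $p$. All cohomology has coefficients in $\F_p$.

\smallskip
\noindent{\bf Step 1.} We remove the principal isotropy group $\gH$.

Each isotropy group acts on its slice as a finite rotation group, or as a circle at the two thin points. So the kernel of every slice representation is conjugate to $\gH$. The set $F$ where it equals $\gH$ is a closed submanifold, and $M=\G/\gH\times_{\mathsf{L}}F$ with $\mathsf{L}=N(\gH)/\gH$. Let $\cX=F\times_{\mathsf L}E\mathsf{L}$. Up to homotopy there is a fibration
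\begin{equation}\label{fib}
\G/\gH\to M\to\cX,
\end{equation}
so $\cX$ is simply connected.

Write $\cX=\cA\cup_\cE\cB$, where $\cA$ lies over a small ball about the vertex of valence three. Then $\cA$ is an oriented $\Disc^3$-bundle over the classifying space of a finite group, and $\cE$ is its sphere bundle. Since the circle in $\Gamma$ is unknotted, the rest of $X$ is the boundary connected sum of the cones at the two thin points, taken along a disc $D$ of principal orbits. Accordingly $\cB=\cB_1\cup_D\cB_2$, where each $\cB_i$ is a $\Disc^4$-bundle over $B\gS^1$. In particular $\cB\simeq\CP^\infty\vee\CP^\infty$, and $\Omega\cB\simeq\T^2\times\Omega\Sph^3$.

\smallskip
\noindent{\bf Step 2.} $H^*(\cB,\cE)$ is a free $H^*(\cB)$-module on one class $u$ of degree two.

The spaces $\cE_i=\cE\cap\cB_i$ have the homotopy types of $B\Z_2\vee B\Z_m$ and of $B\Z_l$, where $l$ is the order of the attached edge. As $m$ is odd, one summand of the wedge is acyclic at $p$. So each pair $(\cB_i,\cE_i)$ has the cohomology of a pair $(B\gS^1,B\Z_k)$, which consists of the disc and circle bundles of a line bundle. Hence $H^*(\cB_i,\cE_i)$ is free on a class $u_i$ of degree two.

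The group $H^j(\cB_i,\cE_i\cup D)$ vanishes for $j<4$, so $u_i$ restricts to a generator of $H^2(D,\partial D)$. After scaling, $u_1$ and $u_2$ therefore come from a class $u$. Multiplication by $u$ maps the absolute Mayer--Vietoris sequence to the relative one, and the claim follows from the five lemma.

\smallskip
\noindent{\bf Step 3.} The Betti numbers of $\Omega\cX$ grow at most polynomially.

Let $\hat\cA,\hat\cB,\hat\cE$ be the restrictions of the path fibration of $\cX$. Their Serre spectral sequences have constant coefficients, so Step 2 gives $H^{j+2}(\hat\cB,\hat\cE)\cong H^j(\hat\cB)$. The Thom isomorphism gives $H^{j+3}(\hat\cA,\hat\cE)\cong H^j(\hat\cA)$. Since $\hat\cA\cup\hat\cB$ is contractible, excision yields
\begin{align*}
\tilde H^j(\hat\cA)&\cong H^{j+1}(\hat\cB,\hat\cE)\cong H^{j-1}(\hat\cB),\\
\tilde H^j(\hat\cB)&\cong H^{j+1}(\hat\cA,\hat\cE)\cong H^{j-2}(\hat\cA).
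\end{align*}
Thus $\hat\cB$ has Poincar\'e series $(1-t^3)^{-1}$. The claim now follows from the principal fibration $\Omega\cB\to\Omega\cX\to\hat\cB$, whose fiber is connected.

\smallskip
\noindent{\bf Step 4.} We return to $M$.

By \eqref{fib}, $\Omega M$ is a principal fibration over a finite connected cover of $\Omega\cX$, and the fiber is the identity component of $\Omega(\G/\gH)$. The cover is a composition of cyclic covers of connected $H$-spaces, each of prime degree. One of degree $q\ne p$ does not change the homology, since its deck transformations are homotopic to the identity. One of degree $p$ multiplies the Betti numbers by at most $p$, since $\F_p[\Z_p]$ is an iterated extension of $p$ trivial modules. As $\G/\gH$ is elliptic, so is $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The algebra $H_*(\Omega M;\F_p)$ is the homology of a minimal Adams--Hilton model \cite{AH,HL}. This is the tensor algebra on the desuspension of $\tilde H_*(M;\F_p)$, with a decomposable differential whose quadratic part is dual to the cup product.

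Suppose one of the two assertions fails. Then for some $p$ the model has at least four generators besides the top one $z$, and the differential vanishes on all of them. In the first case this holds for reasons of degree. In the second it holds because, by Poincar\'e duality, all products of classes in $H^2(M;\F_p)$ vanish. So the homology contains the quotient of the tensor algebra on these generators by the single relation $dz$. This quotient grows exponentially by the Golod--Shafarevich inequality, contradicting Theorem \ref{A}.
\end{proof}

\begin{rem}
(a) For the quadric of the introduction the singular set is a lollipop with orders $(2,3,3)$, and blowing up opens its circle into a tripod with the same orders. So the computation in Case 1 of Theorem \ref{nthree}, which rules out this tripod, cannot be replaced by a topological argument.

(b) Section \ref{rigid} relies on exact equality in Toponogov's theorem. We do not know whether Theorem \ref{A} extends to almost nonnegative curvature.
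\end{rem}

\end{document}
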